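# Trivial-source endotrivial modules for all finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the group of trivial-source endotrivial modules for every finite group and every prime, extending Craven's theorem on sporadic groups. Outside an explicit list of exceptions, it is the group of linear characters of the subgroup generated by the normalizers of the non-trivial subgroups of a Sylow $p$-subgroup. The only exception of $p$-rank greater than 2 comes from $J_3$. The proof uses Grodal's local description of these modules and the classification of finite simple groups.

## 1. Introduction

Let $G$ be a finite group with Sylow $p$-subgroup $S\ne1$, and let $k$ be an algebraically closed field of characteristic $p$. The endotrivial $kG$-modules are those that are invertible under tensor product once projective summands are ignored, and they form an abelian group $T(G)$. Dade introduced them for $p$-groups, where Carlson and Thévenaz later classified them. In general the image of the restriction map $T(G)\to T(S)$ is known as an abstract group (see [Gr, Section 1]). The outstanding problem has been to find its kernel $T(G,S)$, the group of trivial-source endotrivial modules. Grodal [Gr] showed that this is the group of linear characters of a $p'$-group $\Pi(G)=N_G(S)/K_G$, defined in Section 2.

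So far $T(G,S)$ has been computed one family at a time. It is known for $p$-soluble groups [CMT, NR], alternating groups and their covers [CMN2, CHM, LM2, Gr], groups of Lie type in defining characteristic [CMN1], linear groups [CMN3], and groups with dihedral or semidihedral Sylow 2-subgroups [KL]. There are local formulae when $S$ is abelian, or metacyclic of odd order [CT, Mz]. Building on [LM1, Gr], Craven [Cr] found $\Pi(G)$ for all sporadic quasisimple groups, and showed that $J_3$ is the only one of $p$-rank at least 3 with $T(G,S)\neq1$.

Here we treat all finite groups. Put
$$G_0=\langle N_G(Q):1<Q\le S\rangle,\qquad G_1=O^{p'}(G_0),\qquad G^\sharp=G_1/[O_{p'}(G_1),G_1].$$
Thus $G_0=G$ unless $G$ has a strongly $p$-embedded subgroup.

**Theorem 1.1.** *For every finite group $G$ of order divisible by $p$, the group $K_G$ is the preimage of $K_{G^\sharp}$ in $N_{G_1}(S)$, and there is an exact sequence*
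$$1\to\Pi(G^\sharp)\to\Pi(G)\to G_0/G_1\to1 .$$
*If $(G^\sharp,p)$ appears in Table 1 then $\Pi(G^\sharp)$ is as given there. Otherwise $\Pi(G^\sharp)=1$, and so $T(G,S)\cong\mathrm{Hom}(G_0,k^\times)$.*

| $p$ | $G^\sharp$ | $\Pi(G^\sharp)$ | Proof |
|---|---|---|---|
| 2 | $PSL_2(q)$, $q\equiv\pm3 \pmod 8$, $q>5$ | $3$ | 4.2.5 |
| 2 | $3\cdot A_6$, $3\cdot M_{10}$ | $3$ | 4.1 |
| odd | $A_{2p+1}$, $2\cdot A_{2p+1}$ | $4$ | 4.1 |
| odd | $A_n$, $2\cdot A_n$, $2p+2\le n<3p$ | $2$ | 4.1 |
| 3 | $PSL_3^\epsilon(q)$, $(q-\epsilon)_3=3$, $q>4$ | $Q_8$ | 4.2.6 |
| 5 | $Sp_8(2)$; $F_4(2)$ | $2$; $S_3$ | 4.2.4 |
| 5 | $2\cdot F_4(2)$ | $2\times S_3$ | 4.3.3 |
| 5 | $Z\cdot{}^2E_6(2)$, $Z$ of even order | $O_2(Z)$ | 4.3.3 |
| 7 | $2\cdot F_4(2)$ | $2$ | 4.3.3 |
| 5 | $Sp_4(2^5).5$ | $2$ | 4.4 |
| 7 | $G_2(2^7).7$; ${}^2G_2(3^7).7$ | $2$; $3$ | 4.4 |
| 13 | ${}^2F_4(2^{13}).13$ | $2$ | 4.4 |
| 3 | $M_{23}$, $J_2$, $2\cdot J_2$, $J_3$, $Ru$ | $2$ | [Cr] |
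| 3 | $M_{22}$; $HS$; $2\cdot HS$; $2\cdot Ru$ | $Q_8$; $2\times2$; $D_8$; $4$ | [Cr] |
| 3 | $2\cdot M_{22}$, $4\cdot M_{22}$ | $4\rtimes4$ | [Cr] |
| 5 | $J_2$, $2\cdot J_2$, $Fi_{23}$, $Suz$ and its covers | $2$ | [Cr] |
| 5 | $HS$, $2\cdot HS$, $Co_3$ | $4$ | [Cr] |
| 5 | $He$; $Co_2$ | $3$; $S_3$ | [Cr] |
| 7 | $Th$, $BM$, $2\cdot BM$ | $2$ | [Cr] |

*Table 1. The exceptions. Entries separated by semicolons correspond in order. For $2\cdot Ru$ see [Cr, Section 5.1].*

In particular, $\mathrm{Hom}(G_0,k^\times)$ always has index at most 8 in $T(G,S)$, with equality for $2\cdot M_{22}$. Moreover, the special position of $J_3$ persists among all finite groups.

**Corollary 1.2.** *Suppose that $G$ has $p$-rank at least 3 and has an indecomposable trivial-source endotrivial module of dimension greater than 1. Then $G/O_{p'}(G)$ is almost simple. Either its socle has Lie rank 1 in characteristic $p$, or $p=3$ and its socle is $J_3$.*

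Section 3 reduces the problem to central extensions of almost simple groups. Its first step is a non-abelian version of a reduction of Lassueur and Thévenaz [LT]. Section 4 treats the groups that remain. The sporadic groups are quoted from [Cr], and we make no further computer calculations. The rows of Table 1 for $p=2$, and for alternating and linear groups, are known at the level of $T(G,S)$ from the papers above. Simple endotrivial modules for some other entries, such as $F_4(2)$, appear in [LMS, LMa].

Carlson, Grodal, Mazza and Nakano have announced a determination of $T(G,S)$ for groups of Lie type [Gr, Section 1.5], which as far as we know has not appeared. It will overlap with Section 4.2, and the idea of using $\Phi_d$-tori comes from that announcement.

## 2. Preliminary results

Group names follow [At], which is also our source for subgroups, multipliers and character degrees of individual groups. An integer denotes a cyclic group of that order, and $SL^+=SL$, $SL^-=SU$. We often use that a quasisimple group of order divisible by $p$ is generated by its $p$-elements.

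**Definition 2.1.** The group $K_G$ is generated by the elements $g\in N_G(S)$ of the form $g=x_1\cdots x_n$, where $x_i\in O^{p'}(N_G(Q_i))$ for subgroups $Q_i\le S$, and some $y\ne1$ satisfies $y^{x_1\cdots x_{i-1}}\in Q_i$ for all $i$. We set $\Pi(G)=N_G(S)/K_G$.

Following Balmer [Ba], a *weak homomorphism* is a map $\rho$ from $\{g\in G:S\cap S^g\neq1\}$ to a finite $p'$-group such that $\rho(xy)=\rho(x)\rho(y)$ whenever $S\cap S^y\cap S^{xy}\ne1$.

**Theorem 2.2** (Grodal [Gr, Theorems A, D and 4.10]; see also [Cr, Section 3]).

1. *$T(G,S)\cong\mathrm{Hom}(\Pi(G),k^\times)$.*
2. *The map $N_G(S)\to\Pi(G)$ extends to a weak homomorphism $\rho=\rho_G$. Every weak homomorphism on $G$ is $\rho_G$ followed by a homomorphism.*
3. *$T(G,S)$ is isomorphic to the group of conjugation-invariant families $\chi_E\in\mathrm{Hom}(N_G(E),k^\times)$, indexed by the non-trivial elementary abelian $p$-subgroups, such that $\chi_E$ and $\chi_{E'}$ agree on $N_G(E)\cap N_G(E')$ whenever $E<E'$.*

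For $1<Q\le S$, the restriction of $\rho$ to $N_G(Q)$ is a homomorphism. Write $K(Q)=K_G(Q)$ for its kernel. If $Q^g\le S$ then $K(Q^g)=K(Q)^g$, so conjugation defines $K(Q)$ for every non-trivial $p$-subgroup.

**Lemma 2.3.** *Let $P$ and $Q$ be non-trivial $p$-subgroups of $G$.*

1. *$O^{p'}(N_G(Q))\le K(Q)\trianglelefteq N_G(Q)$.*
2. *If $\langle P,Q\rangle$ is a $p$-group then $K(P)\cap N_G(Q)\le K(Q)$. In particular $N_X(Q)\le K(Q)$ whenever $X\le O^{p'}(N_G(P))$.*
3. *If $Q\le S$ and $N_G(S)\le K(Q)$ then $\Pi(G)=1$.*
4. *If $Q\le H\le G$ then $K_H(Q)\le K_G(Q)$.*

*Proof.* Parts (1) and (3) are clear, as is (2) after conjugating $\langle P,Q\rangle$ into $S$. For (4), arrange that $S\cap H$ is a Sylow subgroup of $H$ containing $Q$. Then $\rho_G$ restricts to a weak homomorphism on $H$, and so factors through $\rho_H$. ∎

The next three lemmas are essentially in [Gr, Section 4] and [CT, Mz].

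**Lemma 2.4.** *The groups $O^{p'}(N_G(Q))$, for $1<Q\le S$, generate $G_1$. If $G_1\le H\le G$ then $K_H=K_G$. Also $\Pi(G)/\Pi(G_1)\cong G_0/G_1$.*

*Proof.* The group $X$ that they generate contains $S$ and is normalized by $N_G(S)$. Alperin's fusion theorem gives $G_0=XN_G(S)$, so $X=G_1$. The rest follows from Definition 2.1 and the Frattini argument. ∎

**Lemma 2.5.** *If $M$ is a normal $p'$-subgroup of $G$ then $\Pi(G/M)\cong\Pi(G)/\rho(C_M(S))$.*

*Proof.* Normalizers of $p$-subgroups map onto normalizers in $G/M$. So $K_G$ maps into $K_{G/M}$, and we need surjectivity. A generator of $K_{G/M}$ lifts to a product $g=x_1\cdots x_n$ as in Definition 2.1, except that now $g=mh$ with $m\in M$ and $h\in N_G(S)$. Then $\rho(m)\rho(h)=\rho(g)=1$. Theorem 2.2(2) for $MS$ gives $c\in C_M(S)$ with $\rho(c)=\rho(m)$. Thus $ch\in K_G$ has the same image as $g$. ∎

**Lemma 2.6.** *If $S$ is abelian then $K_G$ is generated by the groups $N_G(S)\cap O^{p'}(C_G(y))$ for $1\ne y\in S$.*

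*Proof.* Here $O^{p'}(N_G(Q_i))$ centralizes $Q_i$, so every $x_i$ in Definition 2.1 lies in $O^{p'}(C_G(y))$. ∎

We also need the classification of groups with a strongly $p$-embedded subgroup.

**Theorem 2.7** ([As, (6.1)]). *Let $G$ have $p$-rank at least 2, and let $\Omega$ be the subgroup generated by its elements of order $p$. Then $G_0<G$ if and only if $\Omega/O_{p'}(\Omega)$ is one of the following:*

- *a simple group of Lie rank 1 in characteristic $p$, or $A_{2p}$ with $p\ge5$;*
- *$SL_2(8).3$, $PSL_3(4)$ or $M_{11}$, with $p=3$;*
- *$Sz(32).5$, ${}^2F_4(2)'$, $McL$ or $Fi_{22}$, with $p=5$;*
- *$J_4$, with $p=11$.*

## 3. Reduction to almost simple groups

Call $G$ *plain* if $K_G=N_G(S)\cap O^{p'}(G)$. By Lemma 2.4 this is equivalent to $\Pi(O^{p'}(G))=1$.

**Lemma 3.1.** *Let $L\trianglelefteq G$ and $R=S\cap L\ne1$. If $N_L(R)\le K_G(R)$ then $G$ is plain. Consequently, a group with a plain subnormal subgroup of order divisible by $p$ is plain.*

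*Proof.* As $N_G(S)\le N_G(R)$, we have $\Pi(G)=N_G(R)/K(R)$. This is a $p'$-quotient of $N_G(R)/N_L(R)\cong G/L$, so its order is at most $|G:O^{p'}(G)|$. Since $K_G\le O^{p'}(G)$, the first claim follows. If $L\trianglelefteq G$ is plain, this applies to $O^{p'}(L)$ by Lemma 2.3(4). Induction gives the second claim. ∎

**Lemma 3.2.** *Let $M$ be a normal $p'$-subgroup of $G$ with $MS$ plain. Then $C_{[M,G_1]}(S)\le K_G$.*

*Proof.* As $MS$ is plain, $\rho_{MS}$ is the restriction of the quotient map $MS\to MS/O^{p'}(MS)$. Hence there is a homomorphism $\theta:MS\to\Pi(G)$ that agrees with $\rho_G$ wherever the latter is defined.

Let $1<Q\le S$ and $x\in O^{p'}(N_G(Q))$. The homomorphisms $m\mapsto\theta(m)$ and $m\mapsto\theta(m^x)$ on $M$ both kill $[M,Q]$. They agree on $C_M(Q)$ because $\rho(x)=1$. Since $M=[M,Q]C_M(Q)$, they are equal. Such elements $x$ generate $G_1$, so $\theta$ kills $[M,G_1]$. ∎

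**Lemma 3.3.** *A $p$-nilpotent group $G=H\rtimes S$ of $p$-rank at least 2 is plain.*

*Proof.* By Lemma 3.1 we may take $S\cong p\times p$. We use induction on $|H|$, and may assume $H=[H,S]\neq1$. The groups $C_H(a)$, for $1\ne a\in S$, generate $H$, so $G=G_1$.

Let $M\le H$ be a minimal normal subgroup of $G$. By induction and Lemma 2.5, $\Pi(G)=\rho(C_M(S))$. By [CMT, NR], we have $T(G,S)=\mathrm{Hom}(G,k^\times)$ for $p$-nilpotent groups of $p$-rank at least 2, so $\Pi(G)$ is perfect. This settles the case where $M$ is abelian.

Otherwise $M=[M,G]$, and by Lemma 3.2 it suffices to show that $MS$ is plain. Write $M=M_1\times\dots\times M_t$, each $M_i$ being the product of an $S$-orbit of simple factors. We need $C_{M_i}(S)\le K_{MS}$ whenever $[M_i,S]\ne1$.

We choose $1\neq a\in S$ so that $C=C_{M_i}(a)$ is a product of simple groups, permuted transitively by $S$, with $[C,S]\ne1$. If $S$ is not faithful on $M_i$, take $a$ in the kernel. If it is faithful then $M_i$ is not simple, because coprime automorphism groups of simple groups are cyclic. Take $a$ to move the factors. Then $C$ is either a product of $p$ diagonal subgroups permuted by $S$, or a single diagonal subgroup on which the stabilizer of a factor acts non-trivially.

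With this choice, $C_{M_i}(S)\le C=[C,S]\le O^{p'}(C_{MS}(a))$, as required. ∎

**Proposition 3.4.** *The natural map $\Pi(G_1)\to\Pi(G^\sharp)$ is an isomorphism. The group $Y=G^\sharp$ satisfies $Y=Y_0=O^{p'}(Y)$. If $\Pi(Y)\ne1$, then $Y$ has a quasisimple normal subgroup $L$ of order divisible by $p$ such that $C_Y(L)=Z(Y)$ is a $p'$-group.*

*Proof.* In $p$-rank 1 we have $O_p(G_1)\ne1$, so both $\Pi(G_1)$ and $\Pi(G^\sharp)$ are trivial by Lemma 3.1. Otherwise the isomorphism comes from Lemmas 3.3, 3.2 and 2.5, applied to $G_1$. The second statement follows from Lemma 2.4.

Suppose that $\Pi(Y)\ne1$. Then $O_p(Y)=1$ by Lemma 3.1, so $F(Y)=O_{p'}(Y)=Z(Y)$. Hence $Y$ has a component, and all its components have order divisible by $p$. Suppose that $L_1\ne L_2$ are components, with Sylow $p$-subgroups $R_1$ and $R_2$. Each $L_i$ centralizes $R_{3-i}$, so $\Pi(L_1L_2)=1$ by Lemma 2.3. This contradicts Lemma 3.1. Thus there is exactly one component $L$, and $C_Y(L)=C_Y(F^*(Y))=Z(Y)$. ∎

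## 4. Determination of $\Pi(G)$

Sections 4.1–4.3 prove the following result, and Section 4.4 adds outer automorphisms.

**Theorem 4.1.** *For the quasisimple groups in Table 1, $\Pi$ is as stated. Let $L$ be any other quasisimple group of order divisible by $p$, with centre of order prime to $p$. Then $\Pi(L)=1$, unless $L$ has cyclic Sylow $p$-subgroups or $L/Z(L)$ appears in Theorem 2.7.*

For sporadic groups and ${}^2F_4(2)'$ this is [Cr, Theorem 1.1 and Section 5.1]. Until Section 4.4 we assume that $S$ is not cyclic.

### 4.1 Alternating groups

Let $p=2$. The group $A_5\cong SL_2(4)$ appears in Theorem 2.7. For $n\ge6$ a Sylow 2-subgroup of $A_n$ is self-normalizing [Ko], as is that of $M_{10}$. So for $3\cdot A_6$, $3\cdot M_{10}$ and $3\cdot A_7$, the group $\Pi$ is the image of the centre $Z$.

If this image is non-trivial then $N_G(Q)=Z\times K(Q)$ for all $Q$. For $3\cdot A_7$ that contradicts Gaschütz's theorem, since the 2-local subgroup $(A_4\times3).2$ of $A_7$ has index prime to 3. In $A_6$ and $M_{10}$, an involution centralizer is a 2-group and the normalizer of a four-group is $S_4$. Their preimages split uniquely over $Z$, and the projections to $Z$ form a family as in Theorem 2.2(3). So $\Pi\cong3$ for $3\cdot A_6$ and $3\cdot M_{10}$.

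Now let $p$ be odd, and write $n=ap+b$ with $a\ge2$ and $0\le b<p$. As $A_6\cong PSL_2(9)$, we may assume $n-p\ge4$. A $p$-cycle centralizes a subgroup $A_{n-p}$, whose preimage in $2\cdot A_n$ is generated by $p$-elements. Hence $\Pi(2\cdot A_n)\cong\Pi(A_n)$ by Lemma 2.5.

Let $G=A_n$. Let $A$ be generated by the $p$-cycles in $S$, and call their supports blocks. Then
$$N_G(S)\le M=N_{S_n}(A)=(AGL_1(p)\wr S_a)\times S_b .$$
Let $M_1\trianglelefteq M$ be generated by the even elements that fix some block pointwise. Then $M_1\le K(A)$ by Lemma 2.3(2).

If $a\ge3$, then $M$ is generated by elements that move points of at most two blocks. Modulo $M_1$, each of these is trivial or equal to a fixed $(p-1)$-cycle on the first block, whose square lies in $M_1$. So $M_1=M\cap G$ and $\Pi(G)=1$.

If $a=2$, the centralizer of a product of two $p$-cycles has a normal Sylow $p$-subgroup, so $K_G=M_1$ by Lemma 2.6. For $b\ge2$ we have $|M:M_1|=4$, so $\Pi(G)\cong2$. For $b\le1$ we have $M/M_1\cong2\wr2$, with all four non-central involutions odd, so $\Pi(G)\cong4$.

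### 4.2 Groups of Lie type

Let $\mathbf G$ be a simple, simply connected algebraic group with Steinberg endomorphism $F$. By [MT, Theorem 24.17], $\tilde G=\mathbf G^F$ is quasisimple unless it is one of
$$SL_2(2),\ SL_2(3),\ SU_3(2),\ Sp_4(2),\ G_2(2),\ Sz(2),\ {}^2G_2(3),\ {}^2F_4(2).\tag{$*$}$$
We exclude these, and regard $B_n(2^a)$ as $C_n(2^a)$. Put $G=\tilde G/O_p(\tilde G)$. Apart from exceptional covers, the groups $L$ of Lie type are quotients of such groups $G$ by central $p'$-subgroups, so Lemma 2.5 applies.

#### 4.2.1 Defining characteristic

Let $G$ have characteristic $p$ and Lie rank at least 2. The diagonal subgroup complements $S$ in $N_G(S)$, and is generated by its intersections with the fundamental subgroups of rank 1. Each of these subgroups is generated by $p$-elements and normalizes a non-trivial unipotent radical contained in $S$. So $\Pi(G)=1$, as in [CMN1].

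#### 4.2.2 The generic case

From now on the characteristic is not $p$. Postponing the Suzuki and Ree groups, let $F$ define an $\mathbb F_q$-structure. For a non-central $p$-subgroup $Q$ of $\tilde G$, with image $\bar Q$ in $G$, let $K(Q)$ be the preimage of $K_G(\bar Q)$ in $N_{\tilde G}(Q)$. Parts (1)–(3) of Lemma 2.3 carry over to these groups.

Let $d$ be the order of $q$ modulo $p$, or modulo 4 if $p=2$. Let $\mathbf A$ be a Sylow $\Phi_d$-torus of $\mathbf G$, with $|\mathbf A^F|=\Phi_d(q)^m$. Put
$$A=O_p(\mathbf A^F),\qquad \mathbf C=C_{\mathbf G}(\mathbf A),\qquad N=N_{\tilde G}(\mathbf A),\qquad W=N/\mathbf C^F.$$
The rational cocharacter space $V$ of $\mathbf A$ is an $m$-dimensional vector space over $\mathbb Q(\zeta_d)$. We use four known facts.

- **(F1)** Subspaces $U\le V$ correspond to $F$-stable subtori $\mathbf A_U\le\mathbf A$. The group $A_U=O_p(\mathbf A_U^F)$ is homocyclic of rank $\dim U$ and exponent $\Phi_d(q)_p>2$ [BM].
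- **(F2)** $W$ acts faithfully on $V$ and is generated by reflections [BM, LS].
- **(F3)** $N$ contains the normalizer of a Sylow $p$-subgroup of $\tilde G$, with the following possible exceptions: $Sp_{2n}(q)$ with $n\ge1$, $q\equiv\pm3\pmod 8$ and $p=2$; and $G_2(q)$, or $SL_3^\epsilon(q)$ with $(q-\epsilon)_3=3$, when $p=3$ [M2, Theorems 5.14 and 5.19].
- **(F4)** For odd $p$, the $p$-rank of $\tilde G$ is $m$ [GLS, Theorem 4.10.3].

Assume that $m\ge2$, which is automatic for odd $p$. Put $\mathbf M_U=C_{\mathbf G}(\mathbf A_U)$, a Levi subgroup, and let $\mathcal H$ be the set of hyperplanes $H$ of $V$ with $\mathbf M_H\ne\mathbf C$. For $H\in\mathcal H$, let $\mathbf X_H$ be the product of the simple components of $\mathbf M_H$ not contained in $\mathbf C$, and put $X_H=\mathbf X_H^F$.

Each $F$-orbit of these components contributes to the Sylow $\Phi_d$-torus $\mathbf A$ of $\mathbf M_H$, and $\mathbf A_H$ is central in $\mathbf M_H$. So there is only one orbit. Thus $X_H$ is a simply connected group of Lie type over an extension of $\mathbb F_q$, and $\Phi_d$ divides its order polynomial exactly once.

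**Lemma 4.2.** *The subgroups $N\cap X_H$, for $H\in\mathcal H$, generate $N$.*

*Proof.* Let $N_1$ be the group they generate, and fix an $F$-stable maximal torus $\mathbf T$ of $\mathbf C$. An element of $N$ that induces a reflection with hyperplane $H$ lies in $\mathbf M_H^F=X_H\mathbf C^F$. So $N=N_1\mathbf C^F$ by (F2). Moreover $\mathbf C^F=[\mathbf C,\mathbf C]^F\mathbf T^F$.

A root $\alpha$ that is not a root of $\mathbf C$ gives a non-zero $\mathbb Q$-linear form on $V$. This is the trace of a $\mathbb Q(\zeta_d)$-linear form, so $\alpha$ vanishes on a hyperplane $H_\alpha$ and is a root of $\mathbf X_{H_\alpha}$. Since the root system is irreducible, the roots outside a proper Levi subgroup span its ambient space. Hence every root of $\mathbf C$ is non-orthogonal to some such $\alpha$, and is then also a root of $\mathbf X_{H_\alpha}$.

It follows that each $F$-orbit of components of $\mathbf C$ lies in some $\mathbf X_H$. As $[\mathbf C,\mathbf C]$ is the direct product of its components, $[\mathbf C,\mathbf C]^F\le N_1$.

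It also follows that the multiplication map $\prod_H(\mathbf T\cap\mathbf X_H)\to\mathbf T$ is surjective on cocharacter groups, since the coroots generate that of $\mathbf T$. Its kernel is therefore connected. By the Lang–Steinberg theorem it is surjective on $F$-fixed points, so $\mathbf T^F\le N_1$. ∎

Call $H\in\mathcal H$ *harmless* if $N\cap X_H\le K(A)$. By Lemma 2.3(2), this holds if $X_H\le O^{p'}(C_{\tilde G}(B))$ for some non-central $B\le A$. If every $H$ is harmless then $N\le K(A)$, and so $\Pi(G)=1$ outside the exceptions in (F3).

Suppose that $A_H$ is central. As $Z(\tilde G)$ is cyclic or $2\times2$, (F1) gives $m=2$. The centre has a $p$-element of order greater than 2 only in types $A^\epsilon$, $D^\epsilon$ and $E_6^\epsilon$ with $\Phi_d(q)=q-\epsilon$, and then $m$ is the rank of $\mathbf G$. So $p=3$ and $\tilde G=SL_3^\epsilon(q)$ with $(q-\epsilon)_3=3$. We set this case aside.

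Now $H$ is harmless whenever $X_H$ is quasisimple. As $\mathbf M_H$ is a proper Levi subgroup, $(*)$ leaves only
$$(X_H,p)=(SL_2(3),2),\quad (SL_2(2),3),\quad (Sp_4(2),5).$$
In the first case $N\cap X_H$ lies in a torus normalizer $Q_8$, so $H$ is harmless by Lemma 2.3(1). In the other two cases $q=2$.

#### 4.2.3 Groups over $\mathbb F_2$ ($p=3$)

Let $X_H\cong SL_2(2)$, and suppose first that $m\ge4$. Given $0\neq U\le H$, let $\mathbf Y_U$ be the simple component of $\mathbf M_U$ containing $\mathbf X_H$; it is $F$-stable. Choose a root $\alpha$ outside $\mathbf M_U$ that is not orthogonal to all roots of $\mathbf Y_U$. Replacing $U$ by $U\cap H_\alpha$ lowers its dimension by 1 and raises the rank of $\mathbf Y_U$.

Two such steps from $U=H$ give $\dim U=m-3$ and $\mathbf Y_U$ of rank at least 3, so $\mathbf Y_U^F$ is quasisimple. The group $A_U$ is non-central, because $m\ge5$ whenever 3 divides $|Z(\tilde G)|$. So $H$ is harmless.

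For $m\le3$, the groups $SL_4(2)\cong A_8$ and $SU_4(2)\cong PSp_4(3)$ have been treated already. In the other groups every hyperplane is harmless, as follows.

- In $SL_5(2)$ and $SL_7(2)$, each $X_H$ is $SL_2(4)$ or $SL_3(2)$.
- In $SL_6(2)$ and $\Omega_8^-(2)$, the group $A$ is a product of three factors acting on separate planes. Each $X_H\cong SL_2(2)$ lies in the subgroup $SL_4(2)\cong\Omega_6^+(2)$ centralizing one factor.
- In ${}^3D_4(2)$, the centralizers of elements of order 3 are $3\times SL_2(8)$ and $3^{1+2}\rtimes SL_2(3)$. Both are generated by 3-elements.
- In $Sp_6(2)$ we have $N=S_3\wr S_3$, and $X_H$ is $SU_2(2)$ or $Sp_2(2)$. The former lies in a centralizer $GU_3(2)=3^{1+2}\rtimes SL_2(3)$, so lies in $K(A)$. The latter lies in $N\cap Sp_4(2)=S_3\wr2$, where $Sp_4(2)$ centralizes a factor of $A$. This intersection is generated by an $SU_2(2)$ and $N\cap Sp_4(2)'=3^2\rtimes4$, so it too lies in $K(A)$.

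#### 4.2.4 Groups over $\mathbb F_2$ ($p=5$)

A Levi factor $Sp_4(2)$ occurs only in $Sp_{2n}(2)$, where $m\ge2$ forces $n\ge4$, and in $F_4(2)$. For $n\ge5$ it lies in a quasisimple group $Sp_{2n-4}(2)$ centralizing an element of $A$, so $\Pi(G)=1$. In the two remaining groups $|S|=25$, and we apply Lemma 2.6.

For $Y=Sp_8(2)$ we have $N_Y(S)/S\cong4\wr2$. If $1\ne x\in S$ then $O^{5'}(C_Y(x))$ is $5\times A_6$ or $5\times A_5$, and meets $N_Y(S)$ in $5\times D_{10}$. So $K_Y/S$ is generated by the six reflections of order 2, and has order 16. Thus $\Pi(Y)\cong2$.

For $G=F_4(2)$, choose $S\le Y\le G$. Here $O^{5'}(C_G(x))\cong5\times A_6$ for all $x$, and it meets $N_G(S)$ in the same group $5\times D_{10}$. Hence $K_G=K_Y$. The group $N_G(S)/S$ is the complex reflection group
$$G_8=\langle s,t\mid s^4=t^4=1,\ s^{ts}=t\rangle .$$
Killing $s^2$ and $t^2$ gives $\Pi(G)\cong S_3$.

#### 4.2.5 The remaining groups for $p=2$

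These are the groups with $m=1$, the symplectic groups in (F3), and ${}^2G_2(q)$. For their Sylow normalizers see [CF, Ko].

Let $G=PSL_2(q)$. If $q\equiv\pm1\pmod 8$ then $N_G(S)=S$. Otherwise $N_G(S)\cong A_4$, and Lemma 2.6 gives $K_G=S$ and $\Pi(G)\cong3$.

Let $G=SL_3^\epsilon(q)$ with $q\equiv-\epsilon\pmod 4$. Then $N_G(S)\le C_G(t)\cong GL_2^\epsilon(q)$ for an involution $t\in S$. For $q=3$ this group is generated by involutions. For $q>3$ it is $SL_2(q)D$, where $D$ is the diagonal torus of order $(q-\epsilon)^2$. Now $D$ is generated by its intersections with the subgroups $SL_2(q)$ centralizing its three involutions. In both cases $K(\langle t\rangle)=C_G(t)$, so $\Pi(G)=1$.

Let $\tilde G=Sp_{2n}(q)$ with $n\ge2$. A Sylow normalizer lies in $M=Sp_2(q)\wr S_n$. Let $B\cong2^n$ be the centre of the base group. If $q>3$, then $M$ is generated by 2-elements. If $q=3$ and $n\ge3$, each factor $Sp_2(3)$ lies in a subgroup $Sp_{2n-2}(3)$ centralizing a non-central element of $B$. In both cases $M\le K(B)$, so $\Pi(G)=1$. The group $PSp_4(3)\cong SU_4(2)$ falls under Section 4.2.1.

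For ${}^2G_2(q)$ we have $N_G(S)/S\cong7\rtimes3$. This is generated by elements of order 3, each lying in an involution centralizer $2\times PSL_2(q)$. So $\Pi(G)=1$.

#### 4.2.6 The remaining groups for odd $p$

If $G=PSL_3^\epsilon(q)$ with $p=(q-\epsilon)_3=3$, then $N_G(S)$ is a Frobenius group $3^2\rtimes Q_8$. So $K_G=S$ by Lemma 2.6, and $\Pi(G)\cong Q_8$.

For odd $p$ different from the characteristic, $Sz(q)$ and ${}^2G_2(q)$ have cyclic Sylow $p$-subgroups. Let $G={}^2F_4(q)$ with $q\ge8$, whose local structure is given in [M1]. As $S$ is not cyclic, $p$ divides one of the numbers $n=q\pm1$ or $n=q\pm\sqrt{2q}+1$. There is a torus $D\cong n\times n$ with normalizer $N=D.W$, where $W$ is $D_{16}$, $GL_2(3)$ or $G_8$. Put $A=O_p(D)$.

The group $W$ is generated by reflections induced by groups $X\cong SL_2(q)$ or $Sz(q)$, where $D\le n\times X$. Hence $N=K(A)D$. Since $|D|$ is odd and an element of $W$ inverts $D$, we get $K(A)=N$. For $p\ge5$ we have $A=S$ and $N=N_G(S)$, so $\Pi(G)=1$.

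Finally, let $p=3$ and let $G$ be $G_2(q)$ with $q\ge4$, or ${}^2F_4(q)$ with $q\ge8$. We have shown that $N\le K(A)$ in both cases. We may take $P=Z(S)$, of order 3, inside $A$. Then $N_G(P)=SL_3^\epsilon(q).2$ is generated by $SL_3^\epsilon(q)$ and an element of $N$ inverting $A$. So $K(P)=N_G(P)$ and $\Pi(G)=1$.

### 4.3 Central extensions

The exceptional part of a Schur multiplier has order a power of the characteristic [GLS, Table 6.1.3]. We discard alternating groups, cyclic Sylow subgroups, $PSL_3(4)$ with $p=3$, and $2\cdot SU_4(2)\cong Sp_4(3)$. The cases left are those in the headings below.

Let $\hat G$ be the full exceptional extension of the group $G$ of Section 4.2, so $\hat G/Z=G$. Except for $F_4(2)$ with $p=5$, we have $\Pi(G)=1$, and so $\Pi(\hat G)=\rho(Z)$.

In each case $\mathrm{Aut}(\hat G)$ is irreducible on $Z$, so $Z\cap K_{\hat G}$ is $1$ or $Z$. To prove that it is $Z$, we may therefore work in any quotient $\hat G/Z_1$ with $Z_1<Z$, by Lemma 2.5. By Lemma 2.3(4), we may also work in a subgroup containing $Z/Z_1$.

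We use the Curtis–Tits theorem [GLS, Theorem 2.9.3]. It states that, in Lie rank at least 3, the group $\mathbf G^F$ is the universal completion of the amalgam of the groups $\langle L_i,L_j\rangle$, where the $L_i$ are the fundamental subgroups of rank 1. Consequently, the images in $G$ of the $\langle L_i,L_j\rangle$ cannot have homomorphic lifts to $\hat G$ that agree on the $L_i$.

#### 4.3.1 The groups $PSU_4(3)$, $\Omega_7(3)$ and $G_2(3)$ ($p=2$)

The group $6_1\cdot PSU_4(3)$ has a faithful character of degree 6, while $PSL_3(4)$ and $2\cdot PSL_3(4)$ have no non-trivial irreducible character of degree less than 10. So the subgroup $PSL_3(4)$ lifts to $SL_3(4)$ in $3_1\cdot PSU_4(3)$. Since $\Pi(SL_3(4))=1$, we get $\Pi(\hat G)=1$.

In $G=\Omega_7(3)$, let $L_0,L_1,L_2,L_3$ be the rank 1 subgroups for the roots $e_1+e_2$, $e_1-e_2$, $e_2-e_3$, $e_3$. For commuting $x,y\in G$, let $c(x,y)\in Z$ be the commutator of their lifts.

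The groups $\langle L_1,L_2\rangle\cong SL_3(3)$ and $\langle L_2,L_3\rangle\cong\Omega_5(3)$ are perfect with multipliers prime to 3, so they lift uniquely. On $L_2$ the two lifts differ by a homomorphism to $Z$ that is invariant under the diagonal subgroup. A diagonal element inverts the root subgroups of $L_2$, so this homomorphism is trivial. The Curtis–Tits theorem now forces $c(L_1,L_3)\ne1$. On the other hand $c(L_1,L_0)=1$, since $L_1L_0=\Omega_4^+(3)$ lies in a subgroup $\Omega_5(3)$.

An involution centralizer in $G_2(3)\le G$ contains $SL_2(3)\circ SL_2(3)$, acting on the natural module as $(2\otimes2)\oplus(1\otimes3)$. We may take the factors to be $L_1$ and a diagonal subgroup $D$ of $L_0\times L_3$. Then $c(L_1,D)\ne1$. So the preimage of $G_2(3)$ is its triple cover, and $Z$ lies in the derived subgroup of one of its involution centralizers. As $\Pi(3\cdot G_2(3))=\rho(Z)$ is abelian, it is trivial. Hence $\Pi(3\cdot\Omega_7(3))=1$ as well.

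#### 4.3.2 The groups $Sp_6(2)$, $PSU_6(2)$ ($p=3$) and $\Omega_8^+(2)$, $G_2(4)$ ($p=3,5$)

In each case a subgroup shows that $\Pi(\hat G)=1$.

- The group $Sp_6(2)=W(E_7)'\le SO(7)$ contains $A_8$, which lifts to $2\cdot A_8$ in $\mathrm{Spin}(7)$. Its centre lies in $K_{2\cdot A_8}$ by Section 4.1.
- We have $2\cdot PSU_4(3)=\Omega_6^-(3)\le\Omega_7(3)\le Fi_{22}$. The central involution of the first group commutes with an element of order 7, so its centralizer in $Fi_{22}$ is $2\cdot PSU_6(2)$. Now apply Section 4.2.1 to $2\cdot PSU_4(3)$.
- The group $2\cdot\Omega_8^+(2)=W(E_8)'$ contains $W(H_4)'=SL_2(5)\circ SL_2(5)$, with the same centre. Each factor centralizes a $p$-element of the other.
- The group $2\cdot G_2(4)$ has a faithful character of degree 12, whereas the least non-trivial degree for $J_2$ is 14. So $J_2\le G_2(4)$ lifts to $2\cdot J_2$, whose centre lies in $K_{2\cdot J_2}$ for $p=3,5$ by [Cr, Section 4.2.2].

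#### 4.3.3 The groups $F_4(2)$ and ${}^2E_6(2)$ ($p=3,5,7$)

Let $p=3$, and suppose that $Z\cap K_{\hat G}=1$. Identify 3-subgroups of $G$ with their unique lifts. Then $N_{\hat G}(P)=Z\times K(P)$, which gives a lift $\sigma_P$ of each 3-local subgroup $N_G(P)$.

Suppose that $L_i$ normalizes both $P$ and $Q$, and let $R\ne1$ be a Sylow 3-subgroup of $L_i$. By Lemma 2.3(2), both $\sigma_P$ and $\sigma_Q$ agree with $\sigma_R$ on $N_{L_i}(R)$. They differ on $L_i$ by a homomorphism to $Z$, so they agree on $L_i$ by the Frattini argument.

Number the diagram $F_4$ with the long roots first. The group $\langle L_1,L_2\rangle$ centralizes $L_4$. Every other $\langle L_i,L_j\rangle$ is conjugate into $\langle L_2,L_3,L_4\rangle$, which centralizes the $SL_2(2)$ of the highest root. So each $\langle L_i,L_j\rangle$ centralizes a subgroup of order 3, and the amalgam lifts. This contradiction shows that $\Pi(\hat G)=1$.

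For ${}^2E_6(2)$ with $p=7$, the group $2^2\cdot{}^2E_6(2)$ contains $7\times2^2\cdot PSL_3(4)$ [Cr, Section 4.2.3]. So $\Pi(\hat G)=1$.

For $F_4(2)$ with $p=5$, the subgroup $Y=Sp_8(2)$ has trivial multiplier and lifts to $\hat G$. All elements of order 5 are conjugate, and one has its $G$-centralizer inside $Y$. Hence $O^{5'}(C_{\hat G}(x))\cong5\times A_6$ for $1\ne x\in S$, and $K_{\hat G}=K_Y$ as in Section 4.2.4. So $\Pi(\hat G)$ is a central extension of $S_3$ by $Z$ containing $Z\times\Pi(Y)$. It is therefore $2\times S_3$.

There remain $F_4(2)$ with $p=7$ and ${}^2E_6(2)$ with $p=5$. Here $|S|=p^2$, $N=N_G(S)$, and $\mathbf C^F$ is a torus of order 49 or 225 respectively. This torus lifts to a normal subgroup $D$ of the preimage $\hat N$ of $N$. The group $W$ is respectively
$$G_5=\langle s,t\mid s^3=t^3=1,\ s^{tst}=s\rangle\quad\text{or}\quad G_8 .$$
Its $p+1$ reflecting hyperplanes $H$ correspond to the subgroups $\langle x\rangle$ of order $p$ in $S$. We have $O^{p'}(C_G(x))=\langle x\rangle\times X_H$, with $X_H\cong SL_3(2)$ or $SL_4(2)$. The group $X_H$ lies in a subgroup $Sp_8(2)$ or $\Omega_{10}^-(2)$, which has trivial multiplier. So it lifts uniquely to a subgroup $\hat X_H\cong X_H$.

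The image of $\hat N\cap\hat X_H$ in $\hat N/D$ maps isomorphically onto the pointwise stabilizer of $H$ in $W$. This gives each reflection a lift to $\hat N/D$, compatibly with powers and conjugation. The lifts of $s$ and $t$ therefore satisfy the defining relations of $W$, and generate a complement to $Z$. This complement contains the lifts of all reflections, so it contains the image of $K_{\hat G}$ by Lemma 2.6.

Hence $Z\cap K_{\hat G}=1$ and $\Pi(\hat G)\cong Z$. Lemma 2.5 gives the values for the central quotients, completing the proof of Theorem 4.1.

### 4.4 Outer automorphisms

Now let $G=G^\sharp$ with $\Pi(G)\ne1$, let $L$ be as in Proposition 3.4, and suppose that $L<G$. As $G=O^{p'}(G)$, the image of $G$ in $\mathrm{Out}(L)$ has order divisible by $p$. By Lemmas 2.3(4) and 3.1,
$$\Pi(Y)\ne1\quad\text{whenever }L\le Y\le G.\tag{$**$}$$
In particular $\Pi(L)\neq1$. Theorem 4.1 and the structure of $\mathrm{Out}(L)$ [GLS, Theorem 2.5.12] leave four cases.

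**The group $3\cdot A_6$ ($p=2$).** The only non-trivial class of outer automorphisms that centralizes $Z(L)$ is that of $M_{10}$. So $G=3\cdot M_{10}$, which was treated in Section 4.1.

**The groups $PSL_2(q)$ with $q\equiv\pm3\pmod 8$ ($p=2$), and $PSL_3^\epsilon(q)$ with $(q-\epsilon)_3=3$ ($p=3$).** Proper covers of $PSL_3(4)$ do not occur, since an outer automorphism of order 3 is fixed-point-free on the exceptional multiplier $4\times4$. As $q$ is not a $p$th power, $G$ contains $Y=PGL_2(q)$ or $PGL_3^\epsilon(q)$. The normalizer in $Y$ of a Sylow $p$-subgroup of $L$ is $S_4$ or $3^2\rtimes SL_2(3)$, which is generated by $p$-elements. So $\Pi(Y)=1$, contrary to $(**)$.

In the last two cases $L$ is a central quotient of a group $\mathbf G^F$, and $\mathrm{Out}(L)$ has cyclic Sylow $p$-subgroups. So $G$ contains $Y=L\rtimes\langle\phi\rangle$, where $\phi$ is a standard field automorphism of order $p$, or the graph automorphism of $SU_3(2^a)$. By Lemma 2.5 we may take $L=\mathbf G^F$ when bounding $\Pi(Y)$. We now write $S$ for a Sylow $p$-subgroup of $Y$ containing $\phi$.

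**Lie rank 1 in characteristic $p$.** Let $UD$ be the standard Borel subgroup, with $D$ diagonal. Then $S=U\langle\phi\rangle$ has normalizer $SC_D(\phi)$. The group $C_L(\phi)$ is of type $SL_2$, $SU_3$ or ${}^2G_2$ in characteristic $p$, so it is generated by $p$-elements. Thus $\Pi(Y)=1$, contrary to $(**)$.

**Cyclic Sylow $p$-subgroups.** Here $p$ is odd and is not the characteristic. We have $F=F_0^p$, with $\phi$ induced by $F_0$. Put $C=C_L(\phi)=\mathbf G^{F_0}$. By the Lang–Steinberg theorem, all elements of order $p$ in the coset $L\phi$ are conjugate.

Let $P$ be the subgroup of order $p$ in $S\cap L$, so that $\Omega_1(S)=P\times\langle\phi\rangle$. A complement to $S$ in $N_Y(S)$ lies in $L$ and centralizes $\Omega_1(S)/P$. By coprime action it centralizes an element of $P\phi$, which we may assume is $\phi$. Hence $\Pi(Y)=\rho(C)$ is a quotient of $C/O^{p'}(C)$.

By $(**)$, the group $C$ appears in $(*)$. Its Sylow $p$-subgroups are cyclic and non-trivial, so $(C,p)$ is one of
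$$(SL_2(2),3),\ (Sz(2),5),\ (Sp_4(2),5),\ (G_2(2),7),\ ({}^2G_2(3),7),\ ({}^2F_4(2),13).$$
In each case $L$ is simple and $\mathrm{Out}(L)$ is cyclic with $p$-part $p$. So $G/L$ is abelian, and $G=Y$. The first two cases give $SL_2(8).3$ and $Sz(32).5$, for which $G_0<G$, so they do not arise.

In the other four cases $C/O^{p'}(C)$ has order $2,2,3,2$ respectively, and $N_C(P)=P\rtimes\mathrm{Aut}(P)$. So any $\lambda\in\mathrm{Hom}(C,k^\times)$ determines a character $\mu$ of $\mathrm{Aut}(P)=\mathbb F_p^\times$. Let $E\ne1$ be an elementary abelian $p$-subgroup of $G$.

- If $E\cap L\ne1$, define $\chi_E$ by applying $\mu$ to the action of $N_G(E)$ on $E\cap L$.
- Otherwise $E$ is conjugate to $\langle\phi\rangle$, whose normalizer is $\langle\phi\rangle\times C$, and we define $\chi_E$ by $\lambda$.

These characters agree on $\langle\phi\rangle\times N_C(P)$, so they form a family as in Theorem 2.2(3). Therefore $\Pi(G)\cong C/O^{p'}(C)$, as in Table 1.

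## 5. Proofs of the main results

*Proof of Theorem 1.1.* Lemma 2.4 and Proposition 3.4 give the description of $K_G$ and the exact sequence. Suppose that $\Pi(G^\sharp)\ne1$. By Proposition 3.4, $G^\sharp$ has no strongly $p$-embedded subgroup. If it is quasisimple, its Sylow $p$-subgroups are therefore not cyclic, and it lies in Table 1 by Theorems 2.7 and 4.1. If it is not quasisimple, it lies in Table 1 by Section 4.4. The values in the table were established in Section 4. ∎

By Theorem 2.7, each group in Table 1 satisfies $G=G^\sharp$, so every listed exception occurs.

*Proof of Corollary 1.2.* Put $\bar G=G/O_{p'}(G)$. If $G_0<G$, then the elements of order $p$ in $\bar G$ generate a simple group of Lie rank 1 in characteristic $p$, since the other groups in Theorem 2.7 have $p$-rank 2. If $G_0=G$, then $G^\sharp$ appears in Table 1, where every entry except $J_3$ has $p$-rank 2. So $p=3$ and $O^{3'}(\bar G)\cong J_3$. In both cases the centralizer of this simple normal subgroup is a normal $p'$-subgroup of $\bar G$, and hence trivial. ∎
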